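\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{summary*}{Summary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cF}{\mathcal F}
\newcommand{\CZ}{\mu_{\mathrm{CZ}}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ShArc}{ShArc}

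\title{Cylindrical contact homology of links of\\ normal surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The link of a normal complex surface singularity carries a canonical contact structure. For the simple singularities, Digiosia computed its cylindrical contact homology as a direct limit over a special sequence of contact forms. We compute it for every normal surface singularity and every nondegenerate dynamically convex form, and, after linearization, for every nondegenerate form. The answer is the part of the cyclic homology of the local fundamental group indexed by the conjugacy classes that bound short holomorphic arcs, with degrees shifted by log discrepancies. This extends the contact McKay correspondence to all normal surface singularities. The answer agrees with the equivariant homology of the space of short arcs exactly when the singularity is not a quotient singularity.
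\end{abstract}

\tableofcontents

\section{Introduction}

Digiosia \cite{Di} (see also his paper with Nelson \cite{DN}) found a contact geometric form of the McKay correspondence. Let $G\subset\mathrm{SU}(2)$ be finite and nontrivial. For a particular sequence of contact forms on $S^3/G$, he showed that the direct limit of the action filtered cylindrical contact homology groups has rank $|\Conj(G)|-1$ in degree $0$, has rank $|\Conj(G)|$ in each positive even degree, and vanishes otherwise.

One may ask whether an arbitrary contact form gives the same answer, and what the answer is for an arbitrary singularity. In general the link has infinite fundamental group and is not Seifert fibered. Theorem \ref{thm:main} settles both questions for surfaces. Section \ref{sec:background} collects the foundations we rely on, and Sections \ref{sec:setup}, \ref{sec:filtered} and \ref{sec:limits} contain the proof.

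\subsection{McKay correspondence and links of surface singularities}

Let $(X,0)\subset\C^n$ be a small conical representative of a normal surface singularity. Its link $Y$ is its intersection with a small sphere, and the complex tangencies of $Y$ form a contact structure $\xi$. Put $\pi=\pi_1(Y)$. We identify free homotopy classes of loops in $Y$, or in $X\setminus0$, with elements of $\Conj(\pi)$.

Let $F$ be an irreducible curve lying over $0$ on some resolution of $X$. Its \emph{log discrepancy} $A(F)\in\Q$ is one plus its coefficient in the exceptional $\Q$-divisor numerically equivalent to the canonical class. Its \emph{meridian} is the boundary of a small holomorphic disc transverse to $F$ at a general point.

\begin{definition}
A class $c\in\Conj(\pi)$ is \emph{positive} if it contains the $m$-fold meridian of some such $F$, with $m\geq1$. Its \emph{age} is the minimum of $mA(F)$ over all these pairs $(F,m)$.
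\end{definition}

Lemma \ref{lem:age} shows that the minimum exists. For $X=\C^2/G$ every class is positive. If $g\in G$ has eigenvalues $e^{2\pi ia_1},e^{2\pi ia_2}$ with $a_j\in(0,1]$, then its age is $a_1+a_2$, which for $g\neq1$ is the age of Ito and Reid \cite{IR}.

A \emph{short arc}, in the sense of Koll\'ar and N\'emethi \cite{KN}, is a holomorphic map $\phi$ from the closed unit disc to $X$ with $\phi^{-1}(0)=\{0\}$. Let $\ShArc_c$ be the space of short arcs whose boundary lies in the class $c$, with the uniform topology and the circle action that rotates the disc. It is nonempty exactly when $c$ is positive (Lemma \ref{lem:age}).

By Burghelea's theorem \cite{Bu}, the cyclic homology of the group algebra $\Q\pi$ is a direct sum over $\Conj(\pi)$. If $g\in c$ has centralizer $C(g)$, the summand is
\begin{equation}\label{eq:HC}
HC_*(\Q\pi)_c=\begin{cases}H_*(C(g)/\langle g\rangle;\Q)&g\text{ of infinite order},\\ H_*(C(g)/\langle g\rangle;\Q)\otimes H_*(\C P^\infty;\Q)&g\text{ of finite order}.\end{cases}
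\end{equation}
The reader may take \eqref{eq:HC} as a definition.

\subsection{Definitions and overview of cylindrical contact homology}

Let $\lambda$ be a nondegenerate contact form for $\xi$, and let $J$ be a compatible complex structure on $\xi$, extended to $\R\times Y$ by $J\partial_r=R_\lambda$. The class $c_1(\xi)$ is torsion (Section \ref{sec:families}). A trivialization of a tensor power of $\xi$ gives each Reeb orbit a rational Conley--Zehnder index, and we put $|\gamma|=\CZ(\gamma)-1$. Meridians are torsion in $H_1(Y)$, because the intersection form of a resolution is nondegenerate. So degrees in positive classes do not depend on the trivialization. Contractible orbits have integer degree.

The form $\lambda$ is \emph{dynamically convex} if $|\gamma|\geq2$ for all contractible $\gamma$. In that case, for generic $J$, the cylindrical complex is the $\Q$-vector space on the good orbits, with
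\begin{equation}\label{eq:diff}
\langle\partial\gamma_+,\gamma_-\rangle=\sum_u\epsilon(u)\frac{m(\gamma_+)}{m(u)}.
\end{equation}
Here $u$ runs over the index one holomorphic cylinders from $\gamma_+$ to $\gamma_-$ modulo translation, $m$ is the covering multiplicity, and $\epsilon(u)$ is the standard sign \cite{BM,HN}.

For general $\lambda$ one must also account for holomorphic planes. Let $(\fA(\lambda),d)$ be Pardon's contact algebra \cite{Pa}, the free supercommutative $\Q$-algebra on the good orbits. We suppress $J$ and the perturbation data from the notation. Call an augmentation $\eta:\fA(\lambda)\to\Q$ \emph{admissible} if it vanishes on all generators other than contractible orbits of degree $0$. The linearized complex $\ker\eta/(\ker\eta)^2$ is spanned by the good orbits and splits over $\Conj(\pi)$. We write $CH^c_*(Y,\lambda,\eta)$ for its homology in the class $c$. If $\lambda$ is dynamically convex and $J$ is generic, this is the homology of \eqref{eq:diff}; see Remark \ref{rem:classical}.

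\subsection{Main result and connections to other work}

As in \cite{Di}, $V[d]$ denotes $V$ with all degrees raised by $d$.

\begin{theorem}\label{thm:main}
Let $(Y,\xi)$ be the link of any normal surface singularity. Every nondegenerate contact form $\lambda$ for $\xi$ has an admissible augmentation. For every such $\lambda$, every admissible $\eta$ and every $c\in\Conj(\pi)$, there is an isomorphism of graded vector spaces
\[
CH^c_*(Y,\lambda,\eta)\cong\begin{cases}HC_*(\Q\pi)_c\,[2\age(c)-2]&\text{if $c$ is positive},\\0&\text{otherwise}.\end{cases}
\]
Moreover, $\xi$ has nondegenerate dynamically convex forms. For each of them, and generic $J$, the left side is the ordinary cylindrical contact homology.
\end{theorem}

For $X=\C^2/G$, each class contributes one copy of $\Q$ in each degree $2\age(c)-2+2i$, $i\geq0$. If $G\subset\mathrm{SU}(2)$, the identity has age $2$ and all other classes have age $1$. This gives the ranks in \cite[Theorem 1.2]{DN} and in the main theorem of \cite{Di}.

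For any other singularity the answer can be read off from a resolution. Contract the chains of rational curves with a free end, as in Section \ref{sec:modification}. What remains are curves $E_v$, with log discrepancies $A_v$, which cross at nodes and pass through cyclic quotient points. Let $E_v^\circ$ be $E_v$ minus the nodes. Table \ref{tab:classes} lists each positive class exactly once.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{||l|l|l|l||}
\hline
Location&Label&$\age(c)$&$HC_*(\Q\pi)_c$\\
\hline\hline
curve $E_v$&$a\in\N$&$aA_v$&$H_*(E_v^\circ;\Q)$\\
\hline
node joining $E_v$ and $E_{v'}$&$(a,b)\in\N^2$&$aA_v+bA_{v'}$&$H_*(S^1;\Q)$\\
\hline
point of type $\frac1\alpha(1,\beta)$ on $E_v$&$a\in\frac1\alpha\N\setminus\N$&$aA_v+\{\beta a\}$&$\Q$\\
\hline
\end{tabular}
\caption{Positive classes of a non-quotient singularity. Here $\N=\{1,2,\dots\}$, and $\{\cdot\}$ is the fractional part.}
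\label{tab:classes}
\end{table}

\begin{corollary}\label{cor:orbits}
A class $c$ contains a Reeb orbit of every contact form for $\xi$, degenerate or not, if and only if $c$ is positive. If $Y$ is not Seifert fibered, then for every such form there is a $\kappa>0$ such that, for all large $T$, there are at least $\kappa T^2$ embedded Reeb orbits of action at most $T$.
\end{corollary}

McLean \cite[\S1]{ML} asked how holomorphic curves in the symplectization of a link are related to arcs, and suggested that short arcs might be the right space to use. For cylindrical contact homology of surface links we obtain the following answer.

\begin{theorem}\label{thm:arcs}
If $X$ is not a quotient singularity, then for every positive class $c$,
\[CH^c_*(Y,\lambda,\eta)\cong H^{S^1}_*(\ShArc_c;\Q)[2\age(c)-2].\]
If $X$ is a quotient singularity and $c$ is the trivial class, then $CH^c_*$ is not isomorphic to any shift of $H_*^{S^1}(\ShArc_c;\Q)$.
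\end{theorem}

\begin{remark}(Earlier computations)
Besides \cite{Di,DN}, Nelson \cite{Ne} treats prequantization bundles, and Haney and Mark \cite{HM} treat Brieskorn manifolds $\Sigma(p,q,r)$ with $1/p+1/q+1/r<1$. For equivariant symplectic cohomology, McLean and Ritter \cite{MR} treat isolated quotient singularities with a crepant resolution. Gathercole and Simeonov \cite{GaS} treat periodic Reeb flows whose inertia orbifold has only even cohomology. The last two papers apply in all dimensions, but all of these computations start from a periodic flow. Bourgeois and Colin \cite{BC} studied the classes carried by an incompressible torus. We know of no earlier computation for general links, nor of the formula in terms of cyclic homology.
\end{remark}

\begin{remark}(Invariance)
In \cite{Di,DN}, the identification of the direct limit with the homology of an arbitrary dynamically convex form is left to announced work of Hutchings and Nelson. We obtain the homology of an arbitrary form from Pardon's construction \cite{Pa}, using an algebraic argument due to Chaidez \cite{Cz}. So virtual counts enter our proof, even when the complex in the statement involves none.
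\end{remark}

\begin{remark}(Coefficients and dimension)
Over $\Z$, Chanda \cite{Cd} shows that classical cylindrical contact homology depends on the contact form, already for the link $\Sigma(2,4,5)$. The formula in Theorem \ref{thm:main} is also special to surfaces. The threefold node has a simply connected link, yet the corresponding homology has rank two in infinitely many degrees \cite{KvK}.
\end{remark}

\subsection{Structure of proof of main theorem}

Section \ref{sec:setup} constructs a degenerate form $\lambda_0$ for $\xi$ whose closed orbits come in families, each having a circle symmetry in its neighborhood. The form is of the plumbing type used in \cite{GS,PS,ML}. We derive it directly from a plurisubharmonic function, which keeps track of homotopy classes and degrees.

Section \ref{sec:filtered} perturbs $\lambda_0$ and shows that each family contributes its own rational homology. This is the Morse--Bott principle of \cite{SZ,Bo}, proved here by automatic transversality. Different families do not interact. For quotient singularities the reason is parity. Otherwise they lie in different free homotopy classes, by Proposition \ref{prop:classes}. That proposition is essentially the theorem of Koll\'ar and N\'emethi that components of the space of short arcs inject into $\Conj(\pi)$. We prove it in Section \ref{sec:classes} because we also need the centralizers.

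Section \ref{sec:limits} shows that the filtered groups form a directed system of injections, whose limit is the homology of any nondegenerate form. The appendix constructs dynamically convex forms and proves Theorem \ref{thm:arcs}.

\section{Background: the contact algebra and its linearizations}\label{sec:background}

The action of a monomial is the sum of the actions of its factors. Let $\fA^0(\lambda)$ be the quotient of $\fA(\lambda)$ by the differential ideal generated by the noncontractible orbits. It is $\Z$-graded. We use the following facts from \cite[Theorem 1.1 and \S\S1.7--1.8]{Pa}.
\begin{enumerate}[(P1)]
\item The coefficient of $\gamma_1\cdots\gamma_k$ in $d\gamma$ is a virtual count of genus zero buildings with these ends and of index $|\gamma|-\sum|\gamma_i|=1$. It is the ordinary weighted count if the compactified moduli space consists of regular curves, and in particular it is zero if that space is empty. Thus $d$ strictly decreases action.
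\item For any two nondegenerate forms for $\xi$, counting genus zero buildings of index zero gives a quasi-isomorphism of algebras $\Phi:\fA(\lambda)\to\fA(\lambda')$. It induces a quasi-isomorphism $\fA^0(\lambda)\to\fA^0(\lambda')$. If $\lambda>\lambda'$, we may and do choose $\Phi$ so that it does not increase action.
\item Let $H^{<a}(\lambda)$ be the homology of the span of the monomials of action less than $a$. There are maps $H^{<a}(\lambda)\to H^{<a'}(\lambda')$ whenever $\lambda/a\geq\lambda'/a'$, compatible with composition. They are induced by inclusion when $\lambda=\lambda'$, and by $\Phi$ when $a=a'$.
\end{enumerate}
If all ends but two of a genus zero surface are contractible, the remaining two are freely homotopic. Hence $\Phi$ pulls admissible augmentations back to admissible ones, and its linearization preserves the class and the degree.

\begin{lemma}\label{lem:regular}
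For any compatible $J$, an index one cylinder in $\R\times Y$ with nondegenerate ends is immersed and regular.
\end{lemma}
\begin{proof}
Trivialize $u^*\xi$, and let $\mu_\pm$ be the indices of the ends. By \cite{HWZ1}, the $\xi$-component of $du$ has at most $\lfloor\mu_+/2\rfloor-\lceil\mu_-/2\rceil$ zeros. This number is $0$ because $\mu_+-\mu_-=1$, so $u$ is immersed. By \cite[Theorem 1]{We}, an immersed genus zero curve is regular if its index exceeds the number of its ends of even Conley--Zehnder index minus two. Here that reads $1>-1$.
\end{proof}

\begin{remark}\label{rem:classical}(The dynamically convex case)
Let $\lambda$ be dynamically convex and $J$ generic. The only admissible augmentation kills every generator. By \cite[Proposition 2.8]{HN}, a genus zero building of index one with one positive and one negative end is a single cylinder. By Lemma \ref{lem:regular} and (P1), the linearized differential is \eqref{eq:diff}.
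\end{remark}

Call a nondegenerate form \emph{$L$-convex} if its contractible orbits of action less than $L$ have degree at least $2$. The good orbits of action less than $L$ then span a complex $CC^L(\lambda)$, whose differential is the linear part of $d$. It is a subcomplex of every admissible linearization. We write $CH^L(\lambda)$ for its homology. Part (a) of the next lemma is the argument of \cite{Cz}.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}[(a)]
\item If $\eta'$ is an admissible augmentation of $\fA(\lambda')$, then $\Phi$ induces isomorphisms $CH^c_*(Y,\lambda,\eta'\Phi)\cong CH^c_*(Y,\lambda',\eta')$.
\item Suppose $H_j(\fA^0(\lambda))$ is $\Q$ for $j=0$ and vanishes for $j<0$. Then any two admissible augmentations give isomorphic groups $CH^c_*$. If $\lambda$ is $L$-convex, the isomorphism commutes with the maps from $CH^L(\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
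Unbounded commutative differential graded $\Q$-algebras form a model category, with quasi-isomorphisms as weak equivalences and surjections as fibrations \cite{Hi}. So do $\Z/2$-graded ones, viewed as algebras over $\Q[s^{\pm1}]$ with $|s|=2$, and so do their augmented versions. Ordering the generators by action shows that $\fA$ and $\fA^0$ are cofibrant.

(a) Linearization is left adjoint to the square zero extension $V\mapsto\Q\oplus V$, which preserves surjections and quasi-isomorphisms. By Ken Brown's lemma, linearization preserves quasi-isomorphisms between cofibrant objects.

(b) Admissible augmentations are the graded maps $\fA^0\to\Q$. By the hypothesis, attaching generators degree by degree gives a cofibrant model of $\fA^0$ generated in positive degrees. This model has only one graded map to $\Q$. So any two admissible augmentations agree in the homotopy category, and hence are the evaluations at $t=0,1$ of a graded map $h:\fA^0\to\Q[t,dt]$.

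Linearize $\fA$ at $h$, that is, tensor its module of K\"ahler differentials with $\Q[t,dt]$. The result is a complex $V\otimes\Q[t,dt]$, where $V$ is the span of the good orbits. Both evaluation maps preserve class and degree. They are quasi-isomorphisms, because on each graded piece of the action filtration they are sums of copies of $\Q[t,dt]\to\Q$. If $\lambda$ is $L$-convex, then $h$ kills all generators of action less than $L$. So $CC^L(\lambda)\otimes1$ is a subcomplex on which both evaluations are the inclusion.
\end{proof}

\section{Geometric setup and dynamics}\label{sec:setup}

A \emph{quotient singularity} is $\C^2/G$, with $G\subset\mathrm U(2)$ finite and acting freely on $S^3$. These are exactly the normal surface singularities with finite $\pi$ \cite{Br}. For them we let $\lambda_0$ be the round form, scaled so that its Reeb flow is multiplication by $e^{2\pi it}$. In Sections \ref{sec:modification} and \ref{sec:model}, $X$ is not a quotient singularity.

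\subsection{An orbifold modification of $X$}\label{sec:modification}

Take the smallest resolution whose exceptional curve has normal crossings, allowing a component to cross itself. A smooth rational component that meets the others in at most two points has self-intersection at most $-2$, since otherwise it could be blown down. The exceptional curve is not just a chain of such components, because $X$ is not a cyclic quotient. Contract each maximal chain of such components that has a free end.

We obtain $X'\to X$ with exceptional curve $E=\bigcup E_v$. Near a \emph{node} there are coordinates with $E=\{zw=0\}$. Near any other point of $E$, the surface $X'$ is the quotient of a bidisc by $(z,w)\mapsto(\zeta z,\zeta^\beta w)$, $\zeta^\alpha=1$, with $\gcd(\alpha,\beta)=1$ and $E=\{z=0\}$. We have $\alpha>1$ exactly at the images of the chains. Let $\Sigma_v$ be the normalization of $E_v$ with small discs around the nodes removed, regarded as an orbifold with cone points of order $\alpha$.

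\begin{lemma}\label{lem:chi}
The orbifold Euler characteristic satisfies $\chi(\Sigma_v)\leq0$. If $\chi(\Sigma_v)=0$ and $\partial\Sigma_v\ne\emptyset$, then one of the following holds for some $e_v\geq2$:
\begin{enumerate}[(i)]
\item $\Sigma_v$ is an annulus, and the normalization of $E_v$ has normal bundle of degree $-e_v$;
\item $\Sigma_v$ is a disc with two cone points of order two, and $2E_v^2=-e_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\Sigma_v$ is closed, then $Y$ is Seifert fibered over it with nonzero Euler number, and $\chi>0$ would make $\pi$ finite. Suppose $\Sigma_v$ has boundary. Positive genus gives $\chi<0$. In genus zero, by maximality of the chains, either $\Sigma_v$ is an annulus or it has at least three boundary circles and cone points in total. In the latter case $\chi\leq0$, with equality only in case (ii).

In (i), a smooth $E_v$ has $e_v\geq2$ by minimality, and a nodal one has $e_v=2-E_v^2\geq3$. In (ii), both contracted chains are single $(-2)$-curves, and each raises the self-intersection by $\frac12$. So $E_v^2$ is a negative integer.
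\end{proof}

\subsection{The model contact form}\label{sec:model}

Let $\widehat X$ be the real oriented blowup of $X'$ along $E$, obtained by using polar coordinates for each local equation of $E$. It is a manifold with corners with interior $X\setminus0$. It has a boundary face over each $E_v$, on which the circle acts by rotating $\arg z$, and a corner torus over each node.

\begin{proposition}\label{prop:model}
The link is isotopic in $\widehat X$ to a hypersurface made of one piece $Y_v$ for each $v$ and one \emph{neck} for each node, on which $\xi$ has a contact form $\lambda_0$ with the following properties, for some integers $n_v>0$.
\begin{enumerate}[(a)]
\item $Y_v$ is the part of the face lying over $\Sigma_v$. The Reeb field on it is $\frac1{n_v}\partial/\partial\arg z$.
\item A neck is $T^2\times[0,1]$, with angles $\theta_1=\arg z$ and $\theta_2=\arg w$, and on it
\[\lambda_0=(n_v+x(s))\,d\theta_1+(n_{v'}+y(s))\,d\theta_2.\]
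Here $(x,y)$ is a convex arc in the first quadrant from the $y$-axis to the $x$-axis. It is tangent to the axes to infinite order at its ends and has nonzero curvature in between.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a potential.} The intersection form on $X'$ is negative definite, so there is a Cartier divisor $D=\sum n_vE_v$ with $n_v>0$ and $D\cdot E_v<0$ for all $v$. Then $-D$ is ample over $X$. After replacing $D$ by a multiple, there are functions $f_i$ on $X$ that generate $\mathcal O(-D)$ and embed a neighborhood of $E$ in projective space. Put $\psi=\frac12\log\sum|f_i|^2$. In the charts,
\begin{equation}\label{eq:psi}
\psi=n_v\log|z|+\rho\qquad\text{or}\qquad\psi=n_v\log|z|+n_{v'}\log|w|+\rho,
\end{equation}
where $\rho$ is smooth and plurisubharmonic, and strictly so away from the orbifold points.

Interpolate linearly between $\psi$ and the logarithm of the norm of $\C^n$. Pass to a normal crossing resolution on which both $(f_i)$ and the maximal ideal are locally principal. There every function in the interpolation is locally a positive combination of the $\log|z_j|$, for the equations $z_j$ of the exceptional curve, plus a smooth function. So none has a critical point in a fixed punctured neighborhood of $0$. Their level sets are strictly pseudoconvex. By Gray's theorem, $(Y,\xi)$ is isotopic to $\{\psi=-C\}$ with its complex tangencies, for large $C$.

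\emph{Step 2: symmetry near the nodes.} Near each orbifold point, add to $\rho$ a small cut-off multiple of $|z|^2+|w|^2$. This makes $\rho$ strictly plurisubharmonic in every chart.

At a node, Taylor expansion gives $\rho=\operatorname{Re}h+\rho_0$, where $h$ is holomorphic and $\rho_0$ is a positive Hermitian form up to higher order. Replacing $z$ by $ze^{h/n_v}$ removes $h$. Now $\rho(0)=0$ and $\rho\geq2\kappa(|z|^2+|w|^2)$ near $0$, for some $\kappa>0$. Replace $\rho$ by the regularized maximum of $\rho$ and $\kappa(|z|^2+|w|^2)+\delta$. For small $\delta>0$ this changes $\rho$ only near the node and keeps it strictly plurisubharmonic. After rescaling the coordinates, the form $\Lambda=d^c\psi=-d\psi\circ i$ is
\[\Lambda=(n_v+|z|^2)\,d\theta_1+(n_{v'}+|w|^2)\,d\theta_2\]
near the node. The linear interpolation from the old $\psi$ to the new one retains the shape \eqref{eq:psi}, so Gray's theorem applies again.

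\emph{Step 3: flowing to the boundary.} By \eqref{eq:psi}, $\Lambda$ extends smoothly to $\widehat X$. On a face it restricts to $n_v\,d\arg z+d^c(\rho|_E)$, which is a contact form with the Reeb field in (a). Fix a large $C$. Inside $\{\psi<-C\}$, round each corner of $\partial\widehat X$ along an arc $(|z|^2,|w|^2)=(x(s),y(s))$ as in (b), with $\sqrt x$ and $\sqrt y$ smooth. This gives a smooth connected hypersurface $Y'$, and $\lambda_0=\Lambda|_{Y'}$ is a contact form satisfying (a) and (b).

On the compact region between $Y'$ and $\{\psi=-C\}$, define $Z$ by $\iota_Z\mathrm{vol}=\Lambda\wedge d\Lambda$, for a positive volume form on $\widehat X$. Away from the faces, $Z$ is a positive multiple of the Liouville field of $\Lambda$, which is the K\"ahler gradient of $\psi$. So $Z$ increases $\psi$ and its flow preserves $\ker\Lambda$. It is transverse to $Y'$ because $\lambda_0$ is contact. It points inward along the faces, hence along all of $Y'$. Since $\psi$ is strictly monotone along $Z$, every trajectory runs from $Y'$ to $\{\psi=-C\}$. Following the trajectories gives the required contactomorphism.
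\end{proof}

\subsection{Families of Reeb orbits, ages and degrees}\label{sec:families}

On a neck, the Reeb field is linear on each torus, in the direction normal to the arc. Each direction $(k,l)$, with $k,l\in\N$ coprime, occurs on exactly one torus $Y_{k,l}$. The orbits there have period $2\pi(k(n_v+x)+l(n_{v'}+y))$.

We call the $Y_v$ and the $Y_{k,l}$ \emph{blocks}. For a quotient singularity the only block is $Y$. Blocks are disjoint, they contain all closed orbits, and only finitely many contain an orbit of period below a given bound.

The Reeb flow on a block $B$ defines an effective circle action. It extends to a neighborhood, preserving $\lambda_0$; on a neck it acts by translations. Let $K$ be its generator of period one and put $H_0=\lambda_0(K)$. The function $H_0$ is constant on $B$ and has positive derivative in the direction away from $B$ at all nearby points outside $B$. For a torus, this minimum is nondegenerate in the normal direction.

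A \emph{family} $\cF$ is a connected component of the space of closed orbits of a given period $T(\cF)$. It has a class $c(\cF)\in\Conj(\pi)$. There are two kinds:
\begin{itemize}
\item the family $(B,m)$ of orbits that make $m\in\N$ turns of the circle action on a block $B$, which is parametrized by $B/S^1$;
\item a single \emph{isolated} orbit, making $a\notin\Z$ turns along an exceptional fiber. It is nondegenerate and elliptic.
\end{itemize}
For a non-quotient singularity the families are labelled exactly as in Table \ref{tab:classes}, where $(Y_{k,l},m)$ has the label $(mk,ml)$.

\begin{proposition}\label{prop:classes}
Suppose $X$ is not a quotient singularity. Then distinct families have distinct classes. Any $g\in c(\cF)$ has infinite order, and $H_*(C(g)/\langle g\rangle;\Q)\cong H_*(\cF;\Q)$.
\end{proposition}

The proof is purely topological and is given in Section \ref{sec:classes}.

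In a chart of $X'$, let $A_1$ and $A_2$ be the log discrepancies of the axes $\{z=0\}$ and $\{w=0\}$, with the value $1$ for an axis not in $E$. Put
\[\omega=z^{A_1}w^{A_2}\,\frac{dz}z\wedge\frac{dw}w.\]
For sufficiently divisible $\nu$, the forms $\omega^\nu$ locally generate the line bundle $\nu(K_{X'}+\sum(1-A_v)E_v)$. This bundle has degree zero on each $E_v$, so it is topologically trivial. Let $\Omega$ be a continuous nowhere zero section. For a quotient singularity we use the chart $\C^2\to X$, with $A_1=A_2=1$ and $\Omega=(dz\wedge dw)^\nu$.

Wedging with the outward normal identifies $\xi$ with $K_X^{-1}$. So $\Omega$ trivializes $\xi^{\otimes\nu}$. In the model of Proposition \ref{prop:model}, this identification is torus invariant on the necks. It extends continuously to the faces, where the vector of $\xi$ with $dw=1$ corresponds to a positive multiple of $z\partial_z\wedge\partial_w$. If $\Omega$ winds $\nu W$ times on a frame $\sigma$ of $\xi$ along an orbit $\gamma$, then
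\begin{equation}\label{eq:degree}
|\gamma|=\CZ^\sigma(\gamma)+2W-1.
\end{equation}

\begin{lemma}\label{lem:age}
A class is positive if and only if it bounds a short arc, and if and only if it is the class of a family. The ages are those of Table \ref{tab:classes}, or $a_1+a_2$ in the quotient case.
\end{lemma}
\begin{proof}
Multiples of meridians bound short arcs. Lift a short arc to $X'$ and restrict it to a small disc. In a chart centered at the image of $0$ it becomes $(t^au_1(t),t^bu_2(t))$, with $u_j$ zero-free and $a>0$, $b\geq0$ rational, unless it lies in a non-exceptional axis. At a node its boundary is homotopic to the family labelled $(a,b)$. Elsewhere $b\equiv\beta a\pmod\Z$, and shrinking $w$ to zero homotopes the boundary to the family labelled $a$. In the quotient case every class contains a closed orbit. If the arc has class $[g]$, we choose coordinates diagonalizing $g$, and then $a,b>0$ and $(a,b)\equiv(a_1,a_2)\pmod{\Z^2}$.

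Now take a pair $(F,m)$, on a resolution that we may assume dominates $X'$, and coordinates $(t,y)$ at a general point of $F=\{t=0\}$. Substituting $t^m$ for $t$ gives a one-parameter family of such arcs, $(t^au_1(t,y),t^bu_2(t,y))$. By the definition of $A(F)$, the form $\omega$ pulls back to $t^{mA(F)}\frac{dt}t\wedge dy$ times a unit. By direct substitution it is $t^{aA_1+bA_2}\frac{dt}t\wedge dy$ times a holomorphic function. Hence
\[mA(F)\geq aA_1+bA_2.\]

Conversely, each of the exponent pairs $(a,b)$ above is a lattice vector of a toric chart. It is $m$ times the primitive vector of a toric divisor $F$, for which equality holds. In the quotient case we apply this to $\C^2/\langle g\rangle$ and push forward to $X$. That map is unramified off the origin, so it preserves both $mA(F)$ and the $m$-fold meridian. Thus the class of every family is positive.

By Proposition \ref{prop:classes}, the class of a non-quotient singularity determines the location and label of the family. Minimizing $aA_1+bA_2$ over the remaining freedom gives Table \ref{tab:classes}. In the quotient case the minimum is at $(a,b)=(a_1,a_2)$.
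\end{proof}

Define the \emph{degree} $d(\cF)$ of a family as follows. For an isolated orbit it is the degree of that orbit. For $(B,m)$ it is $2W-2$, with $W$ computed in a frame invariant under the circle action.

\emph{Non-quotient singularities.} For $(Y_v,a)$ we have $W=aA_v$, and for the family labelled $(a,b)$ we have $W=aA_v+bA_{v'}$. For an isolated orbit making $a$ turns, put $b=\{\beta a\}\in(0,1)$. The frame $\sigma=e^{2\pi ibs}\partial_w$, $s\in[0,1]$, closes up in the quotient and has $W=aA_v+b$. The flow preserves $\partial_w$, so its rotation number in this frame is $-b$ and $\CZ^\sigma=-1$. In all three cases $d(\cF)=2\age(c(\cF))-2$.

\emph{Quotient singularities.} The orbits of class $[g]$ and period $T$ correspond to the lines on which $g$ acts by $e^{2\pi iT}$, modulo $C(g)$. If $a_1=a_2$, there is a family $Y/S^1\cong S^2$ for each period $T=a_1+j$, $j\geq0$. It has $W=2T$, hence degree $2\age(g)-2+4j$.

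If $a_1<a_2$, there is one isolated orbit for each period $a_1+j$ and each period $a_2+j$. For $T=a_1+j$, the frame $e^{2\pi ia_2s}\partial_w$ has $W=T+a_2$ and rotation number $T-a_2$. By \eqref{eq:degree} the degree is $2\lfloor T-a_2\rfloor+2W=2\age(g)-2+4j$. Exchanging the axes, the period $a_2+j$ gives degree $2\age(g)+4j$.

\begin{summary*}
By these computations, Proposition \ref{prop:classes} and \eqref{eq:HC}, every positive class $c$ satisfies
\begin{equation}\label{eq:sum}
\bigoplus_{c(\cF)=c}H_*(\cF;\Q)[d(\cF)]\cong HC_*(\Q\pi)_c[2\age(c)-2].
\end{equation}
Either the sum has one term, or it is supported in degrees $2\age(c)+2\Z$. Contractible families have degree at least $2$.
\end{summary*}

\section{Computation of filtered cylindrical contact homology}\label{sec:filtered}

Let $S\subset[0,\infty)$ be the set of finite sums of periods of $\lambda_0$. It is closed and discrete. Fix $L>0$ outside $S$. For a form close to $\lambda_0$, each orbit of action less than $2L$ is close to an orbit of $\lambda_0$. We call the period of the latter its \emph{weight}.

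\subsection{Perturbation by Morse functions}

Choose disjoint invariant neighborhoods $U$ of the blocks that contain an orbit of period less than $L$, and write $\Sigma=U/S^1$. Fix a $J$ that is invariant under the torus action on the necks and under the circle action near each block. If $\lambda$ is an invariant form on $U$ and $H=\lambda(K)$, Cartan's formula gives $dH=-\iota_Kd\lambda$, that is,
\begin{equation}\label{eq:K}
K=HR_\lambda+J\grad H,\qquad -JK=H\partial_r+\grad H.
\end{equation}
The gradient is taken on $\Sigma$ for the metric $d\lambda(\cdot,J\cdot)$ and lifted to $\xi$.

Choose a compactly supported function $f$ on each $\Sigma$ as follows.
\begin{itemize}
\item If $B$ is a torus, $\Sigma$ is an annulus. Let $f$ be the cosine of its angular coordinate, multiplied by a cutoff in $s$ equal to $1$ near $B$.
\item Otherwise, let $f$ be Morse on $B/S^1$, with $f(p)=\ind(p)$ at its critical points and a local minimum at each cone point. Near the boundary of $B/S^1$ and beyond it, let $f$ depend only on the collar coordinate, with positive outward derivative at the boundary.
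\end{itemize}
Put $H=H_0+\varepsilon f$, and let $\lambda_\varepsilon$ be $(H/H_0)\lambda_0$ on each $U$ and $\lambda_0$ elsewhere. For small $\varepsilon>0$ the function $H$ is Morse, its critical points lie in $B/S^1$, and they satisfy
\begin{equation}\label{eq:order}
H(p)>H(q)\implies\ind(p)>\ind(q).
\end{equation}
In particular no gradient line joins two saddles. The gradient points outward near the ends of $\Sigma$. So the Morse complex of $H$, with the cone points treated as ordinary minima, computes $H_*(B/S^1;\Q)$.

\begin{lemma}\label{lem:orbits}
For small $\varepsilon$, the orbits of $\lambda_\varepsilon$ of action at most $L$ are nondegenerate and good. They come from the families of period less than $L$. An isolated family $\cF$ gives one orbit, of degree $d(\cF)$. A family $\cF=(B,m)$ gives one orbit $\gamma_p$, of degree $d(\cF)+\ind(p)$, over each critical point $p$ of $H$.
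\end{lemma}
\begin{proof}
By \eqref{eq:K}, the Reeb field projects to $V_\varepsilon=-J\grad H/H$ on $\Sigma$. At a point of $B/S^1$ the Hessian of $H_0$ is degenerate. So the linearization $M$ of $V_0$ there has zero trace and determinant, and is nilpotent.

As $\varepsilon\to0$, orbits of action at most $L$ subconverge to an orbit of $\lambda_0$, and their projections converge to a point of some $B/S^1$. Work in a uniformizing chart, iterating $\alpha$ times at a cone point. If the projections were nonconstant, their velocities, normalized in the supremum norm, would subconverge to a nonzero periodic solution of $\dot v=Mv$ with mean zero. There is no such solution, because solutions are polynomial. So the orbits lie over critical points.

Isolated orbits persist with their degrees. In an invariant frame $\sigma$, the linearized flow along $\gamma_p$ is $\exp(-sJ\Hess_pH)$, $s\in[0,m]$. The eigenvalues of $J\Hess_pH$ are nonzero and tend to zero with $\varepsilon$. Hence $\gamma_p$ is nondegenerate, $\CZ^\sigma(\gamma_p)=\ind(p)-1$, and \eqref{eq:degree} gives its degree. Saddles are not cone points, so the fibers over them are positive hyperbolic. All other fibers are elliptic. Thus no orbit is bad.
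\end{proof}

\subsection{Cylinders over Morse trajectories}

\begin{lemma}\label{lem:cylinders}
For small $\varepsilon$, consider the genus zero buildings for $\lambda_\varepsilon$ with one positive and one negative end, of the same weight $T<L$.
\begin{enumerate}[(a)]
\item Each is a chain of cylinders between orbits of a single family, and each nontrivial cylinder has positive index.
\item The index one cylinders from $\gamma_p$ to $\gamma_q$ correspond bijectively, modulo translation, to the negative gradient lines of $H$ from $p$ to $q$.
\item For suitable orientations of the generators, each such cylinder contributes to \eqref{eq:diff} the Morse sign of its gradient line.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The integral of $d\lambda_\varepsilon$ over the building tends to zero with $\varepsilon$. Over a plane it is at least the smallest action. So there are no planes, and the building is a chain of cylinders.

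Take such cylinders $u_j$ with $\varepsilon_j\to0$. Their gradients are uniformly bounded. Otherwise a nonconstant finite energy plane with zero $d\lambda_0$-area would bubble off, which is impossible \cite{Ho}. So, for any $s_j$, translates of $u_j(\cdot+s_j,\cdot)$ subconverge to a finite energy cylinder with zero $d\lambda_0$-area, whose loops have action $T$. This is a trivial cylinder over an orbit of period $T$ \cite{HWZ1}. Hence, for large $j$, the projection of $u_j$ to $Y$ lies in any given neighborhood of the orbits of period $T$. Being connected, it lies near a single family.

A nontrivial cylinder strictly decreases action. So the family is some $(B,m)$, the cylinder lies in $\R\times U$, and it runs from $\gamma_p$ to $\gamma_q$ with $H(p)>H(q)$. Its index is $\ind(p)-\ind(q)$, which is positive by \eqref{eq:order}.

(b) By Lemma \ref{lem:regular}, the index one cylinders modulo translation form a discrete set. They all lie in $\R\times U$, so the circle acts on this set, and it must act trivially. Thus the circle moves a cylinder $u$ by translations, through a continuous homomorphism $S^1\to\R$. This homomorphism is zero. So the image of $u$ is invariant, and it is an orbit of the commuting fields $K$ and $JK$. Since $u$ is immersed, it is an unbranched cover of this orbit, and it can be parametrized so that
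\[\partial_tu=mK,\qquad\partial_su=m(H\partial_r+\grad H).\]
Its projection to $\Sigma$ is a gradient line, tending to $p$ and $q$ as $s\to+\infty$ and $s\to-\infty$. Conversely, each such line determines one solution up to translation and reparametrization.

(c) The gradient line and the point $p$ avoid the cone points, which are minima. So $m(u)=m(\gamma_p)=m$, and the contribution of $u$ is $\epsilon(u)$.

Recall how this sign is defined \cite{BM,Pa}. To an orbit $\gamma$ one assigns the orientation line $o(D_\gamma)$ of a Cauchy--Riemann operator $D_\gamma$ over $\C$ whose positive end is modelled on the asymptotic operator of $\gamma$. Gluing gives
\begin{equation}\label{eq:glue}
o(D_u)\otimes o(D_{\gamma_q})\cong o(D_{\gamma_p}),
\end{equation}
and $\epsilon(u)$ compares \eqref{eq:glue} with the orientation of $\ker D_u$ given by translation. The tangential part of the linearized operator of an immersed curve is complex linear. So we may take $D_u$ to be the normal operator, acting on $u^*\xi$.

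In an invariant frame, $D_u=\partial_s+i\partial_t+P(s)$, where $P$ tends to $-m\Hess H$ at both ends. For $D_{\gamma_p}$, take the operator on the trivial bundle with fiber $T_p\Sigma$ that equals $\bar\partial$ near the origin and $\partial_s+i\partial_t-\varrho(s)m\Hess_pH$ on the end, where $\varrho$ is a cutoff function. Do the same at $q$.

These operators commute with rotation of the domain. So do the glued operator and the linear homotopy from it to $D_{\gamma_p}$. Each therefore splits into a rotation invariant part and a complementary part. The kernel and cokernel of the complementary part are representations of the circle without fixed vectors. Such representations are canonically oriented, and equivariant gluing and homotopy respect these orientations. So \eqref{eq:glue} is determined by the invariant parts, which are ordinary differential operators.

The invariant part of $D_{\gamma_p}$ is onto, and evaluation at the origin identifies its kernel with the negative eigenspace $T_p^-$ of $\Hess_pH$. This identifies $o(D_{\gamma_p})$ with $o(T_p^-)$, independently of the base point on $\gamma_p$, because $T_p^-=0$ at a cone point. Written as graphs over $r$, invariant cylinders are the solutions of $dx/dr=\grad\log H$. The invariant part of $D_u$ is the linearization of this equation, and translation acts as the time shift. So \eqref{eq:glue} is the isomorphism $o(\R\dot x)\otimes o(T_q^-)\cong o(T_p^-)$ given by the linearized gradient flow. This is the isomorphism that defines the Morse sign.
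\end{proof}

\subsection{The filtered groups}

\begin{proposition}\label{prop:filtered}
Every neighborhood of $\lambda_0$ contains a nondegenerate $L$-convex form $\lambda>\lambda_0$ such that, compatibly with free homotopy classes,
\[CH^L_*(\lambda)\cong\bigoplus_{T(\cF)<L}H_*(\cF;\Q)[d(\cF)].\]
Moreover, the homology of each step of the weight filtration injects into $CH^L_*(\lambda)$.
\end{proposition}
\begin{proof}
Take $0<\varepsilon\ll\delta\ll1$, and let $\lambda$ be a nondegenerate form very close to $(1+\delta)\lambda_\varepsilon$. The constant factor does not affect orbits or moduli spaces. The orbits of Lemma \ref{lem:orbits} persist, no others appear below $L$, and $\lambda$ is $L$-convex.

By compactness \cite{BEHWZ}, Lemma \ref{lem:cylinders}(a) remains true for $\lambda$. So the index one buildings between orbits of equal weight are single cylinders, and they are regular. By compactness and the implicit function theorem they correspond to those of $\lambda_\varepsilon$, with the same signs and multiplicities. By (P1), the weight preserving part of the differential is therefore the sum of the Morse complexes of the families.

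The first page of the spectral sequence of the weight filtration is thus the right side. By the remarks after \eqref{eq:sum}, in each class it either has a single weight or has no two degrees differing by one. So the spectral sequence degenerates, which gives both claims.
\end{proof}

\section{Direct limits of filtered cylindrical contact homology}\label{sec:limits}

\subsection{Cobordism maps}

If $\lambda$ is $L$-convex, then $d\gamma$ and $\Phi\gamma$ have no constant term when $\gamma$ has action less than $L$. So for $L$-convex forms $\lambda>\lambda'$, the linear part of $\Phi$ is a chain map $CC^L(\lambda)\to CC^L(\lambda')$.

\begin{lemma}\label{lem:cobordism}
For each $L\notin S$ there is a neighborhood $\mathcal U_L$ of $\lambda_0$ such that this map is a quasi-isomorphism whenever $\lambda,\lambda'\in\mathcal U_L$.
\end{lemma}
\begin{proof}
Choose a threshold $a\le L$ in each component of $[0,L]\setminus S$, the last one being $L$. The weight of a monomial is the sum of the weights of its factors. Take $\delta>0$, and then $\mathcal U_L$, so small that $\lambda<(1+\delta)\lambda'$ and the following holds for both forms and every threshold $a$: no monomial has action in $[a/(1+\delta),a(1+\delta)]$, and a monomial has action less than $a$ exactly when it has weight less than $a$. By (P3) there are maps
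\[H^{<a/(1+\delta)}(\lambda')\to H^{<a}(\lambda)\xrightarrow{\Phi}H^{<a}(\lambda')\to H^{<a(1+\delta)}(\lambda).\]
Both composites of two consecutive arrows are induced by inclusions that are equalities. So the middle arrow is an isomorphism.

Thus $d$ and $\Phi$ preserve the weight filtration below $L$. By the five lemma, $\Phi$ is a quasi-isomorphism on the graded piece $\fA_T$ of each weight $T<L$. The induced operators on graded pieces do not decrease word length, because generators have positive weight. So, for $T>0$, there are exact sequences of complexes
\[0\to\fA_T^{\geq2}\to\fA_T\to V_T\to0,\]
compatible with $\Phi$. Here $\fA_T^{\geq2}$ is spanned by the words of length at least two, and $V_T$ is the weight $T$ piece of $CC^L$.

We show by induction on $T$ that $\Phi$ is a quasi-isomorphism on $V_T$. Word length gives a finite filtration of $\fA_T^{\geq2}$. Its quotients are sums of tensor products of symmetric powers of the $V_{T'}$ with $T'<T$. Over $\Q$ these operations preserve quasi-isomorphisms. So $\Phi$ is a quasi-isomorphism on $\fA_T^{\geq2}$, and hence on $V_T$. The weight filtration of $CC^L$ is finite, and the lemma follows.
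\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:orbits}}

Choose $L_N\nearrow\infty$ outside $S$. By Proposition \ref{prop:filtered}, applied with $L=L_N$, we can choose forms $\lambda_1>\lambda_2>\dots>\lambda_0$, converging to $\lambda_0$, with $\lambda_N\in\mathcal U_{L_1}\cap\dots\cap\mathcal U_{L_N}$. Fix maps $\Phi_N:\fA(\lambda_N)\to\fA(\lambda_{N+1})$. In the composite
\[CH^{L_N}(\lambda_N)\to CH^{L_N}(\lambda_{N+1})\to CH^{L_{N+1}}(\lambda_{N+1}),\]
the first arrow is an isomorphism by Lemma \ref{lem:cobordism}, and the second is injective by Proposition \ref{prop:filtered}. Therefore
\begin{equation}\label{eq:limit}
\varinjlim_NCH^{L_N}_*(\lambda_N)\cong\bigoplus_\cF H_*(\cF;\Q)[d(\cF)].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathfrak B_N\subset\fA(\lambda_N)$ be the subalgebra generated by the orbits of action less than $L_N$. Since the maps $\Phi_N$ do not increase action, they take $\mathfrak B_N$ to $\mathfrak B_{N+1}$, and they eventually carry any element of $\fA(\lambda_N)$ into some $\mathfrak B_M$. Hence
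\[\varinjlim\fA(\lambda_N)=\varinjlim\mathfrak B_N.\]
By $L_N$-convexity, taking the constant term is an augmentation of $\mathfrak B_N$, compatible with $\Phi_N$. It defines an augmentation of the limit, which restricts to admissible augmentations $\eta_N$ of $\fA(\lambda_N)$ with $\eta_N=\eta_{N+1}\Phi_N$.

For the same reason, the linearizations at $\eta_N$ have the same direct limit as their subcomplexes $CC^{L_N}(\lambda_N)$. By Lemma \ref{lem:algebra}(a), the maps between the linearizations are quasi-isomorphisms. So each $CH_*(Y,\lambda_N,\eta_N)$ maps isomorphically to \eqref{eq:limit}.

Let $\lambda$ be any nondegenerate form, and take $\Phi:\fA(\lambda)\to\fA(\lambda_1)$. Then $\eta_1\Phi$ is admissible, and by Lemma \ref{lem:algebra}(a) its linearized homology is \eqref{eq:limit}. By (P2), $\fA^0(\lambda)$ is quasi-isomorphic to $\varinjlim\fA^0(\lambda_N)$. This is also the limit of the subalgebras generated by the contractible orbits of action less than $L_N$, all of which have degree at least $2$. So Lemma \ref{lem:algebra}(b) applies, and every admissible augmentation gives \eqref{eq:limit}.

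All of these isomorphisms preserve class and degree. The formula now follows from \eqref{eq:sum} and Lemma \ref{lem:age}. The last assertions are Proposition \ref{prop:convex} and Remark \ref{rem:classical}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
The form $\lambda_0$ has orbits only in positive classes. Conversely, let $c$ be positive, and let $T(c)$ be the least period of a family in $c$. Let $\lambda$ be nondegenerate, scaled so that $\lambda<\lambda_0$, and let $\eta$ be admissible.

For large $N$, the group $CH^{L_N}(\lambda_N)$ has a nonzero element in the class $c$, represented by orbits of action less than $T(c)+1$. It is nonzero in the limit \eqref{eq:limit}, hence in $CH^c_*(Y,\lambda_N,\eta_N)$. Take $\Phi:\fA(\lambda_N)\to\fA(\lambda)$. By Lemma \ref{lem:algebra}(b) the element is also nonzero in $CH^c_*(Y,\lambda_N,\eta\Phi)$, and by Lemma \ref{lem:algebra}(a) its image in $CH^c_*(Y,\lambda,\eta)$ is nonzero. As $\Phi$ does not increase action, $\lambda$ has an orbit in $c$ of action at most $T(c)+1$. By approximation and the Arzel\`a--Ascoli theorem, the same holds for degenerate $\lambda<\lambda_0$.

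If $Y$ is not Seifert fibered, it has a neck. The families $(Y_{k,l},1)$ in that neck have distinct classes and periods $O(k+l)$. These classes are not proper powers, because a root would lie in the centralizer, which is the group $\Z^2$ of the neck (Section \ref{sec:classes}). So the orbits found above are distinct and embedded. The number of coprime pairs with $k+l\leq T$ grows quadratically in $T$.
\end{proof}

\subsection{Homotopy classes of Reeb orbits and proof of Proposition \ref{prop:classes}}\label{sec:classes}

By Lemma \ref{lem:chi}, each $\Sigma_v$ is a Euclidean or hyperbolic orbifold with geodesic boundary. So the fibers of $Y_v$ have infinite order in $\pi_1(Y_v)$, and its boundary tori are $\pi_1$-injective. Hence $\pi$ acts on the Bass--Serre tree, whose vertices are the lifts of the $Y_v$ to the universal cover and whose edges are the lifts of the necks. The tree is a point if there are no necks.

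The stabilizer of a vertex $x$ is a copy of $\pi_1(Y_v)$, in which the regular fiber $h_x$ is central. The stabilizer of an edge $xy$ is $\Z h_x\oplus\Z h_y$, which we write additively. We need two facts about a vertex $x$ over $\Sigma_v$.
\begin{enumerate}[(i)]
\item If $\chi(\Sigma_v)<0$, the stabilizers of two distinct edges at $x$ meet in $\langle h_x\rangle$. Indeed, a nontrivial hyperbolic isometry cannot translate two distinct boundary geodesics.
\item If $\chi(\Sigma_v)=0$ and $\partial\Sigma_v\neq\emptyset$, then $x$ has exactly two neighbors $y$ and $y'$. The two edge stabilizers coincide, and $h_y+h_{y'}=e_vh_x$ with $e_v\geq2$. For an annulus this is the plumbing relation. A disc with two cone points of order two is double covered by an annulus, and the Euler number relative to the neighboring meridians doubles to $2E_v^2=-e_v$.
\end{enumerate}

Let $g$ represent the class of a family. It is a nontrivial element of infinite order in a vertex or edge group. Let $P(g)$ be the union of the Reeb trajectories in the universal cover that $g$ translates forward. The closed orbits in the class of $g$ are these trajectories modulo $C(g)$. Each component of $P(g)$ is one of the following:
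\begin{itemize}
\item the lift of $Y_v$ at a vertex $x$, where $g=ah_x$ with $a\in\N$;
\item the lift of a torus at an edge $xy$, where $g=ah_x+bh_y$ with $a,b\in\N$;
\item the lift of an exceptional fiber at a vertex $x$, where $g\notin\langle h_x\rangle$.
\end{itemize}
We claim that $P(g)$ has just one component.

In the third case $g$ acts on the universal cover of $\Sigma_v$ by a nontrivial rotation. It fixes only one point there and preserves no boundary line. So $x$ is the only fixed point of $g$ in the tree, and the claim holds.

Otherwise, each vertex or edge carries at most one component. Suppose there are two, and let $x_0,\dots,x_n$ be the shortest path containing both of their locations. Then $g$ fixes this path. In the group of its $i$th edge write
\[g=k_ih_{x_{i-1}}+l_ih_{x_i}.\]
The first component gives $k_1>0$ and $l_1\geq0$, and the second gives $l_n>0$. If $n=1$, both coordinates are positive, so both components lie at the same edge, which is impossible. Hence $n\geq2$.

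Suppose that $k_i>0$ and $k_i+l_i>0$ for some $i<n$, as is true for $i=1$. Then $g\notin\langle h_{x_i}\rangle$, although $g$ fixes two edges at $x_i$. By (i) we are in case (ii), and so
\[(k_{i+1},l_{i+1})=(l_i+ek_i,\,-k_i)\qquad\text{for some }e\geq2.\]
Again $k_{i+1}>0$ and $k_{i+1}+l_{i+1}>0$. By induction, $l_n=-k_{n-1}<0$. This contradiction proves the claim, so the class of $g$ contains only one family.

The centralizer $C(g)$ preserves $P(g)$. The stabilizer of $P(g)$ is $\pi_1(Y_v)$, $\Z^2$ or $\Z$ in the three cases, and it centralizes $g$. So it equals $C(g)$. Accordingly, $C(g)/\langle g\rangle$ has a finite normal subgroup with quotient $\pi_1^{\mathrm{orb}}(\Sigma_v)$, $\Z$ or the trivial group. Since $\Sigma_v$ is aspherical, its rational homology is that of $\Sigma_v$, $S^1$ or a point. This is $H_*(\cF;\Q)$.\qed

\appendix
\section{Appendix}

\subsection{Existence of nondegenerate dynamically convex forms}

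For hypertight forms on toroidal manifolds in general, see Colin and Honda \cite{CH}.

\begin{proposition}\label{prop:convex}
The contact structure $\xi$ has a nondegenerate dynamically convex form. If $X$ is not a quotient singularity, the form can be chosen with no contractible Reeb orbit.
\end{proposition}
\begin{proof}
In the quotient case, a small nondegenerate perturbation of $\lambda_0$ lifts to a strictly convex hypersurface in $\C^2$, which is dynamically convex by \cite{HWZ2}.

Otherwise we use a closed invariant set $Z$ that contains no degenerate orbit, and multiply the form by a function close to $1$ that equals $1$ to infinite order along $Z$. This keeps $Z$ invariant and does not change the flow on it. The usual Baire argument for nondegeneracy needs only perturbations supported near a given orbit, so a generic such form is nondegenerate.

If $Y$ has a neck, start from $\lambda_0$. Let $Z$ consist of two tori of irrational slope in each neck, one very near each end. The closure of each component of $Y\setminus Z$ is $\pi_1$-injective, and it carries a closed $1$-form that is positive on the Reeb field. On the middle of a neck take $d\theta_1+d\theta_2$. Near $Y_v$ take a flat connection form, which exists because $\Sigma_v$ has boundary. Positivity persists under perturbation and rules out contractible orbits.

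If $Y=Y_v$, start from $\lambda_\varepsilon$, and let $Z$ be the preimage of the saddle level $\{f=1\}$. Its only closed orbits are hyperbolic. The universal cover of $Y$ is $\widetilde\Sigma_v\times\R$, with $K$ lifting to the unit field along $\R$. Each component of $\{f\neq1\}$ in $\widetilde\Sigma_v$ contains a single extremum, and it is bounded because gradient lines have bounded length. There are finitely many components up to deck transformations. Over each of these finitely many, a vector field close enough to $R_{\lambda_0}$ strictly increases the $\R$-coordinate. So, for small $\varepsilon$ and a small perturbation, no orbit lifts to a closed curve.
\end{proof}

\subsection{Short arcs and proof of Theorem \ref{thm:arcs}}

Suppose first that $X$ is not a quotient singularity, and let $c=c(\cF)$. Let $\phi'$ denote the lift of $\phi\in\ShArc_c$ to $X'$. By the proof of Lemma \ref{lem:age}, the class $c$ determines the row and location in Table \ref{tab:classes}, and the orders of contact of $\phi'$ with $E$.

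The lift depends continuously on $\phi$. To see this, let $\phi_j\to\phi$, and use the projective embedding and the function $\psi$ from Step 1 of Proposition \ref{prop:model}. By Stokes' theorem, the Fubini--Study area of $\phi_j'$ on the disc $D_\delta$ is $\int_{\partial D_\delta}\phi_j^*d^c\psi$ minus a residue that depends only on the orders of contact. So it converges to the area of $\phi'|_{D_\delta}$, which is small when $\delta$ is small. The boundary circles lie near $\phi'(0)$. By the monotonicity lemma, $\phi_j'(D_\delta)$ lies in a small affine ball around $\phi'(0)$ for large $j$. The maximum principle then gives $\phi_j'\to\phi'$ uniformly.

Define $\ell(\phi)=\lim_{t\to0^+}\phi(t)\in\partial\widehat X$. It lies in a set $B_c$, which is the open face over $E_v$, a corner torus, or an exceptional fiber, according to the row of Table \ref{tab:classes}. The map $\ell:\ShArc_c\to B_c$ is continuous. It is equivariant for a locally free circle action on $B_c$ with $B_c/S^1\simeq\cF$.

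Let $V\subset B_c$ be an open set lying over a bidisc chart. The rescalings $\phi(t)\mapsto\phi(st)$, $0<s\le1$, preserve $\ell$ and move any compact subset of $\ell^{-1}(V)$ into the subspace of arcs contained in the chart. In the chart, a coordinate that defines a branch of $E$ has the form $t^ae^{h(t)}$ with $\operatorname{Re}h<0$. Any other coordinate is a fixed power of $t$ times a holomorphic map to the unit disc. Contract $h$ linearly to $-1+i\operatorname{Im}h(0)$, and contract any other coordinate linearly to its value at $t=0$. This retracts the subspace onto a section of $\ell$ over $V$.

So $\ell^{-1}(V)\to V$ is a weak homotopy equivalence. These sets $V$ cover $B_c$ and are closed under intersection, so $\ell$ is a weak equivalence by \cite[Theorem 6]{Mc}. Hence $H_*^{S^1}(\ShArc_c;\Q)\cong H_*(\cF;\Q)$. The first claim now follows from Proposition \ref{prop:classes} and Theorem \ref{thm:main}.

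Now let $X=\C^2/G$, and let $c$ be trivial. By Theorem \ref{thm:main}, $CH^c_*$ has rank at most one in each degree. We exhibit two independent classes in $H_2^{S^1}(\ShArc_c;\Q)$. Fix a small $\delta>0$.

The linear arcs $t\mapsto[\delta tv]$, $v\in S^3$, give an equivariant map $S^3\to\ShArc_c$. The image of $[S^3/S^1]$ is a class on which the Euler class of the circle action is nonzero.

For $(a,b)\in\R\times\C$ on the sphere $(a-1)^2+|b|^2=1$, consider the arc
\[t\mapsto[\delta t(t-a),\ \delta tb].\]
It is short, because $b=0$ forces $a\in\{0,2\}$. This sphere of arcs gives a second class, on which the Euler class vanishes. Apply to it the Gysin map $H_2^{S^1}\to H_3$, followed by evaluation at $t=1$. The result is the class in $H_3(X\setminus0;\Q)$ of the map $S^2\times S^1\to X\setminus0$ given by the boundaries of the arcs. The same formula extends its lift to a map $B^3\times S^1\to\C^2$ with a single zero, at $(a,b,t)=(1,0,1)$, and this zero is transverse. So the map has degree $\pm|G|$, and the second class is nonzero. The two classes are therefore independent.\qed

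\end{document}
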